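# Pseudo-Sylvester group rings: one-relator groups, surface groups and a classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every crossed product of a division ring with a torsion-free one-relator group is a pseudo-Sylvester domain whose universal division ring of fractions is Hughes-free. In characteristic zero we characterize the finitely presented groups whose group algebra is a pseudo-Sylvester domain. We also show that the complex group algebra of a closed hyperbolic surface group is never a Sylvester domain, answering a question of Henneke and López-Álvarez.

## 1. Introduction

Throughout, $E$ is a division ring with prime field $k$, and "f.g." means finitely generated.

The *inner rank* $\operatorname{irk}A$ of a matrix over a ring $R$ is the least $r$ such that $A$ factors through $R^r$. Its *stable rank* is $\rho^*(A)=\lim_s(\operatorname{irk}(A\oplus I_s)-s)$. A nonzero stably finite ring is a *pseudo-Sylvester domain* if $\rho^*(A)+\rho^*(B)\le n$ whenever $A$ has $n$ columns and $AB=0$. The same condition on the inner rank defines *Sylvester domains*.

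A locally indicable group $G$ is a *Lewin group* if every crossed product $E*G$ has a universal division ring of fractions that is Hughes-free. Jaikin-Zapirain [J] conjectured that all locally indicable groups are Lewin.

### Previous results

Henneke and López-Álvarez [HL] proved that $E*G$ is a pseudo-Sylvester domain when $G$ is free-by-$\mathbb Z$. Sánchez-Peralta [SP] extended this to torsion-free virtually free-by-cyclic 3-manifold groups. The strongest result I know is due to Jaikin-Zapirain, Kudlinska and Sánchez-Peralta [JKS, Theorem 1.6]: if $G$ is torsion-free and virtually free-by-cyclic, then $E*G$ is a pseudo-Sylvester domain and $G$ is Lewin. By a result announced in [OA], this covers the torsion-free *hyperbolic* one-relator groups. All f.g. groups in these classes are residually finite.

For an arbitrary torsion-free one-relator group, Lewin and Lewin [LL] embedded $E[G]$ in a division ring in 1978, and left open whether that ring is universal. Jaikin-Zapirain and Linton [JL] proved that, over a field of characteristic zero, the group algebra is coherent and its Hughes-free division ring has weak dimension at most one.

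### New results

**Theorem A.** *Let $G$ be any torsion-free one-relator group. Every crossed product $E*G$ is a coherent pseudo-Sylvester domain, and its universal division ring of fractions is Hughes-free. In particular, $G$ is a Lewin group.*

This holds in every characteristic. It includes groups that are not residually finite, such as $BS(2,3)$ and the Baumslag–Gersten group. The Lewin–Lewin division ring coincides with the Hughes-free one whenever the latter exists [FS, Theorem 7.8], so Theorem A shows that it is universal.

**Theorem B.** *Let $K$ be a field of characteristic zero and $G$ a finitely presented group. Then $K[G]$ is a pseudo-Sylvester domain if and only if*

1. *$G$ is locally indicable,*
2. *$\operatorname{cd}_{\mathbb Q}G\le2$,*
3. *$b_2^{(2)}(G)=0$, and*
4. *all f.g. projective $K[G]$-modules are stably free.*

*The conditions are sufficient for every countable group. For such groups, (1)–(3) alone imply that $K[G]$ is coherent and that its Hughes-free division ring is a universal localization of $K[G]$.*

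Condition (4) holds for every torsion-free group that satisfies the $K$-theoretic Farrell–Jones conjecture with coefficients [HL]. I do not know whether it follows from (1)–(3).

**Theorem C.** *Let $K$ be a field that is not algebraic over a finite field. Let $\Gamma$ be a locally indicable group containing the fundamental group of a closed hyperbolic surface. Then $K[\Gamma]$ has a f.g. stably free module that is not free, so it is not a Sylvester domain.*

In [HL] it is asked whether the complex group algebras of closed hyperbolic surface groups, orientable or not, have stably free cancellation. By Theorem C, none of them does.

Theorems A and B rest on two general results. Call an embedding of a ring $R$ in a division ring $\mathcal E$ **almost flat** if
$$\operatorname{Tor}_2^R(\mathcal E,-)=0\quad\text{and}\quad \operatorname{Tor}_2^R(-,\mathcal E)=0 .$$

**Theorem D.** *A ring of left and right global dimension at most $2$ is a pseudo-Sylvester (respectively Sylvester) domain if and only if it has an almost flat embedding and its f.g. projective modules are stably free (respectively free).*

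The criterion of [HL] requires $\operatorname{Tor}_1^R(\mathcal E,\mathcal E)=0$, and it requires all f.g. submodules of $\mathcal E$ to be finitely presented. Theorem D needs neither.

**Theorem E.** *Let $G$ be locally indicable with $\operatorname{cd}_kG\le2$, and suppose that $R=E*G$ has an almost flat embedding. Then $R$ is coherent and has a Hughes-free division ring of fractions $\mathcal D_R$. The embedding $R\subset\mathcal D_R$ is almost flat and is a universal localization. If all f.g. projective $R$-modules are stably free, then $\mathcal D_R$ is the universal division ring of fractions.*

Combination theorems for Hughes-free embeddings are the subject of the recent preprint [FGS]. I have not seen its full text, so the existence of Hughes-free embeddings proved here may overlap with it. Nothing from it is used.

## 2. Conventions and quoted results

Modules are left modules unless stated otherwise, and matrices act on rows from the right.

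For a crossed product $R=\bigoplus_{g\in G}R_g$ and a subset $X\subset G$, put $R_X=\bigoplus_{g\in X}R_g$. We write $\tilde g$ for a unit in $R_g$. Characters of $G$ are applied to homogeneous units through their degrees.

Let $E*G\to\mathcal D$ be a homomorphism to a division ring. For $H\le G$, let $\mathcal D_H$ be the division subring generated by the image of $R_H$. Let $\phi\colon H\to\mathbb Z$ be nonzero with kernel $N$, and let $t$ be a homogeneous unit whose degree generates $H/N$. We call $\mathcal D$ **$\phi$-free** if the powers of $t$ are linearly independent over $\mathcal D_N$. In that case $\mathcal D_H$ is the Ore division ring of a skew Laurent polynomial ring over $\mathcal D_N$, so it embeds in the skew Laurent series ring $\mathcal D_N((t))$.

The ring $\mathcal D$ is *Hughes-free* if $\mathcal D=\mathcal D_G$ and it is $\phi$-free for all nonzero characters $\phi$ of all f.g. subgroups.

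We use the following known results.

**(F1)** [Ma] The map $\mathcal D\mapsto\operatorname{rk}_{\mathcal D}$ is a bijection from isomorphism classes of epic division $R$-rings to integer-valued Sylvester rank functions. These are the functions $\rho$ from matrices to nonnegative integers satisfying $\rho(0)=0$, $\rho(1)=1$, $\rho(AB)\le\min(\rho(A),\rho(B))$ and
$$\rho\begin{pmatrix}A&C\\0&B\end{pmatrix}\ge\rho(A\oplus B)=\rho(A)+\rho(B).$$

**(F2)** [Co, §§7.1–7.2] Let $\Sigma$ be the set of matrices that are invertible over an epic division $R$-ring $\mathcal D$. The universal localization $R_\Sigma$ is local with residue ring $\mathcal D$. Every element of $R_\Sigma$ or $\mathcal D$ has the form $uC^{-1}v$, with $C\in\Sigma$ and $u,v$ a row and a column over $R$.

**(F3)** [Co, §§5.5–5.6 and 7.5] A pseudo-Sylvester domain has a universal division ring of fractions, whose rank function is $\rho^*$. Its f.g. projective modules are stably free. The Sylvester domains are the pseudo-Sylvester domains whose f.g. projective modules are free. If $F$ is a free group, then $E*F$ is a fir, hence a Sylvester domain (see [HL]).

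**(F4)** Let $G$ be locally indicable. A Hughes-free division ring $\mathcal D_R$ for $R=E*G$ is unique if it exists [Hu]. If $G$ is countable and $K$ is a field of characteristic zero, then $\mathcal D_{K[G]}$ exists, and $b_2^{(2)}(G)=\dim H_2(G;\mathcal D_{\mathbb Q[G]})$ [JLA].

**(F5)** [Gr, Theorem 8.1 and Corollary 8.3] Fix a Conradian left order on a locally indicable group $G$. Let $E((G))$ be the left $R$-module of series $\sum_g v_g$, with $v_g\in R_g$ and well-ordered support. If $\mathcal D_R$ exists, the action of $R$ on $E((G))$ extends to $\mathcal D_R$.

**(F6)** [FS, §3] Let $G$ be an HNN extension of a locally indicable group $H$, let $R=E*G$, and suppose that $\mathcal D_{R_H}$ exists. Then $R$ embeds in the corresponding HNN extension of the ring $\mathcal D_{R_H}$, and that ring embeds in a division ring. Thus $R$ embeds in a division ring in which $R_H$ generates $\mathcal D_{R_H}$.

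## 3. Almost flat embeddings

If $J$ is the kernel of a map $\alpha\colon P\to P'$ of projective modules and $\mathcal E$ is a right module, dimension shifting gives
$$\operatorname{Tor}_2^R(\mathcal E,\operatorname{coker}\alpha)=\ker(\mathcal E\otimes_RJ\to\mathcal E\otimes_RP).\tag{3.1}$$

**Lemma 3.1.** *Let $R$ be a subring of a division ring $\mathcal U$. Suppose that every matrix $A$ over $R$ factors through a f.g. projective module $P$ with $\dim\mathcal U\otimes P=\operatorname{rk}_{\mathcal U}A$. Then $R\subset\mathcal U$ is almost flat. Moreover, the kernel of a matrix is projective whenever it is f.g.*

*Proof.* Let $J$ be the kernel of $B\colon R^n\to R^l$. Take finitely many elements of $J$ as the rows of a matrix $A$, and factor $A$ as $R^m\to P\to R^n$ as in the hypothesis. After tensoring with $\mathcal U$, the first map is onto and the second is injective.

Projective modules embed in their tensor products with $\mathcal U$. Hence $P\to R^n$ is injective and its composite with $B$ is zero.

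So every finite subset of $J$ lies in a projective submodule $P\subset J$ for which $\mathcal U\otimes P\to\mathcal U^n$ is injective. This proves the last assertion. It also shows that $\mathcal U\otimes J\to\mathcal U^n$ is injective. By (3.1) and direct limits, $\operatorname{Tor}_2^R(\mathcal U,-)=0$. Dualizing the factorizations gives the other side. ∎

The next proposition uses the inner rank relative to projective modules, as in Schofield [Sc]. The argument for (a) appears in [HL] and [JL]. The duality argument in (b) is modelled on the treatment of Ore domains by Dicks and Sontag [DS].

**Proposition 3.2.** *Let $R$ have left and right global dimension at most $2$, and let $R\subset\mathcal E$ be almost flat. Put $\beta(M)=\dim\mathcal E\otimes_RM$. For a map $\alpha$ of f.g. projective modules, put*
$$\rho(\alpha)=\min\{\beta(P):\alpha\text{ factors through the f.g. projective module }P\}.$$

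**(a)** *The kernel $J$ of a map $P\to P'$ of f.g. projective modules is f.g. projective, and $\mathcal E\otimes J\to\mathcal E\otimes P$ is injective. The same holds on the right. In particular, $R$ is coherent.*

**(b)** *If the composite of maps $P'\xrightarrow{\alpha}P\xrightarrow{\alpha'}P''$ of f.g. projective modules is zero, then $\rho(\alpha)+\rho(\alpha')\le\beta(P)$.*

**(c)** *There is a division ring of fractions $\mathcal U$ of $R$ with $\operatorname{rk}_{\mathcal U}=\rho$.*

**(d)** *The embedding $R\subset\mathcal U$ is almost flat, and $\dim\mathcal U\otimes J=\beta(J)$ for every f.g. submodule $J\subset R^n$.*

**(e)** *$\mathcal U$ is a universal localization of $R$.*

*Proof.* (a) The module $J$ is a second syzygy, hence projective. Injectivity follows from (3.1).

Write $J$ as a summand of a free module $R^{(I)}$. The finite-dimensional space $\mathcal E\otimes J$ lies in $\mathcal E^{I_0}$ for some finite $I_0\subset I$. Since $R\subset\mathcal E$, we get $J\subset R^{I_0}$. So $J$ is a summand of $R^{I_0}$.

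(b) Write $P^*=\operatorname{Hom}_R(P,R)$. Put $J=\ker\alpha'$ and $Q=\ker(P^*\to J^*)$. Both are f.g. projective by (a). The map $\alpha$ factors through $J$. The dual of $\alpha'$ factors through $Q$, so $\alpha'$ factors through $Q^*$.

By (a), $\mathcal E\otimes J$ is a subspace of $\mathcal E\otimes P$, and $Q\otimes\mathcal E$ is a subspace of the dual space $P^*\otimes\mathcal E$. These subspaces annihilate each other. Hence $\beta(J)+\beta(Q^*)\le\beta(P)$.

(c) Clearly $\rho\ge\operatorname{rk}_{\mathcal E}$, so $\rho(a)=1$ for $0\ne a\in R$. The product inequality and $\rho(A\oplus B)\le\rho(A)+\rho(B)$ are immediate. Suppose that
$$\begin{pmatrix}A&C\\0&B\end{pmatrix}=\begin{pmatrix}X_1\\X_2\end{pmatrix}\begin{pmatrix}Y_1&Y_2\end{pmatrix}$$
is a factorization through $P$. Then $X_2Y_1=0$, and (b) gives
$$\rho(A)+\rho(B)\le\rho(Y_1)+\rho(X_2)\le\beta(P).$$
Now apply (F1).

(d) If $P=R^ne$ with $e$ idempotent, then $\beta(P)=\operatorname{rk}_{\mathcal E}e\le\rho(e)\le\beta(P)$. So $\dim\mathcal U\otimes P=\beta(P)$, and $R\subset\mathcal U$ is almost flat by Lemma 3.1.

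For f.g. $J\subset R^n$, take an exact sequence $0\to P\to R^m\to J\to0$. Applying (a) to both $\mathcal E$ and $\mathcal U$ gives $\beta(J)=m-\beta(P)=\dim\mathcal U\otimes J$.

(e) In the notation of (F2), let $uC^{-1}v$ lie in the maximal ideal of $R_\Sigma$, with $C$ of size $n$. Then $\left(\begin{smallmatrix}C&v\\u&0\end{smallmatrix}\right)$ has $\mathcal U$-rank $n$. It therefore factors through a projective module that becomes free of rank $n$ over the local ring $R_\Sigma$. Over $R_\Sigma$ we may write
$$\begin{pmatrix}C&v\\u&0\end{pmatrix}=\begin{pmatrix}X\\x\end{pmatrix}\begin{pmatrix}Y&y\end{pmatrix}$$
with $X,Y$ square. Since $C=XY$ is invertible and the ring is local, $X$ and $Y$ are invertible. Thus $uC^{-1}v=xy=0$, and $R_\Sigma=\mathcal U$. ∎

**Proof of Theorem D.** Suppose that $R$ has an almost flat embedding and that its f.g. projective modules are stably free. As a subring of a division ring, $R$ is stably finite.

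If $A$ factors through $P$ and $P\oplus R^s\cong R^{\beta(P)+s}$, then $\operatorname{irk}(A\oplus I_s)\le\beta(P)+s$. So $\rho^*\le\rho$. Also $\operatorname{rk}_{\mathcal D}\le\rho^*$ for every division $R$-ring $\mathcal D$. Therefore
$$\rho^*=\rho=\operatorname{rk}_{\mathcal U},\qquad\text{and $\mathcal U$ is universal.}\tag{3.2}$$
By Proposition 3.2(b), $R$ is a pseudo-Sylvester domain.

Conversely, let $R$ be a pseudo-Sylvester domain. Its f.g. projective modules are stably free by (F3). If $\rho^*(A)=r$, then for some $s$ there is a factorization $A\oplus I_s=\binom{X_1}{X_2}(Y_1\ Y_2)$ through $R^{r+s}$. Since $X_1Y_2=0$ and $X_2Y_2=I_s$, the matrix $A$ factors through $P=\ker Y_2$, and $P\oplus R^s\cong R^{r+s}$. By (F3), Lemma 3.1 applies to the universal division ring of fractions.

The statement for Sylvester domains now follows from (F3). ∎

Note that the converse direction did not use the bound on global dimension.

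## 4. Lemmas on crossed products

Let $R=E*G$. For a right $R$-module $M$ and a left $R$-module $W$, the space $M\otimes_EW$ is a $k[G]$-module via
$$g(m\otimes w)=m\tilde g^{-1}\otimes\tilde gw.$$
We identify left and right $k[G]$-modules through $g\mapsto g^{-1}$. When $\mathcal D_{k[G]}$ exists, this anti-automorphism extends to it by uniqueness.

There are natural isomorphisms
$$\operatorname{Tor}_i^R(M,W)\cong H_i(G;M\otimes_EW),\qquad \operatorname{Ext}^i_R(W,W')\cong H^i(G;\operatorname{Hom}_E(W,W')).\tag{4.1}$$
Indeed, in each case both sides are $\delta$-functors of the first variable and agree in degree zero. They vanish in positive degrees when that variable is free, because the coefficient module is then induced or coinduced.

In particular, $R$ and all its subrings $R_H$ have left and right global dimension at most $\operatorname{cd}_kG$. Since $R$ is free over $R_H$ on both sides, an almost flat embedding of $R$ restricts to one of $R_H$.

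The idea of studying diagonal actions through Malcev–Neumann series comes from [JL].

**Lemma 4.1.** *Let $G$ be locally indicable, and suppose that $\mathcal D_R$ and $\mathcal D_{k[G]}$ exist.*

**(a)** *If $M$ or $W$ is a $\mathcal D_R$-vector space, then the $k[G]$-module $M\otimes_EW$ embeds in a $\mathcal D_{k[G]}$-vector space. In particular, nonzero elements of $k[G]$ act injectively on it.*

**(b)** *If $\operatorname{cd}_kG\le2$ and $H_2(G;\mathcal D_{k[G]})=0$, then $R\subset\mathcal D_R$ is almost flat.*

*Proof.* (a) Passing to $R^{\rm op}$ if necessary, assume that $W$ is a $\mathcal D_R$-space. By (F5) it embeds in a direct sum of copies of $E((G))$, so we may take $W=E((G))$.

Let $M((G))$ be the space of series $\sum_g m_g\,g$ with $m_g\in M$ and well-ordered support. Let $G$ act on it by left translation, leaving the coefficients unchanged. The map
$$M\otimes_EE((G))\to M((G)),\qquad m\otimes\sum_gv_g\mapsto\sum_g(mv_g)\,g$$
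is equivariant. It is injective, as one sees by writing a tensor with $E$-independent first factors.

The $k$-linear functionals on $M$ embed $M((G))$ equivariantly in a product of copies of $k((G))$. This product is a $\mathcal D_{k[G]}$-space by (F5).

(b) The functor $H_2(G;-)$ vanishes on $\mathcal D_{k[G]}$-spaces. It is left exact on $k[G]$-modules because $H_3$ vanishes. Apply (a) and (4.1). ∎

The next lemma is a case of Waldhausen's method of Mayer–Vietoris presentations [Wa].

**Lemma 4.2.** *Let $G=\langle H,t\mid tat^{-1}=\theta(a),\ a\in A\rangle$ be an HNN extension, and let $R=S*G$ for some ring $S$. If $R_H$ and $R_A$ are left coherent of finite left global dimension, then $K_0(R_H)\to K_0(R)$ is onto.*

*Proof.* The Bass–Serre tree has vertices $Hg$ and edges $Ag$, where $Ag$ joins $Hg$ to $Htg$. For a nonempty finite subtree $Y$, put
$$V_Y=\bigoplus_{Hg\in Y}R_{Hg},\qquad W_Y=\bigoplus_{Ag\in Y}R_{Ag}.$$
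These are f.g. free modules over $R_H$ and $R_A$ respectively. The sequence
$$0\to R\otimes_{R_A}W_Y\xrightarrow{\partial}R\otimes_{R_H}V_Y\to R\to0,\qquad \partial(x\otimes m)=x\otimes m-x\tilde t^{-1}\otimes\tilde tm,$$
is exact: multiplication identifies it with the augmented chain complex of $Y$ with coefficients in $R$.

Let $P=R^ne$ with $e$ idempotent. Let $C$ be the complex $R^n\xrightarrow{e}R^n\xrightarrow{1-e}R^n$ in degrees $2,1,0$, so that $H_1(C)=0$ and $H_0(C)\cong P$.

Choose finite subtrees $Y_2\subset Y_1\subset Y_0$ with $Y_ig\subset Y_{i-1}$ for $i=1,2$ and all $g$ in the support of $e$. The modules $W_{Y_i}^n$ and $V_{Y_i}^n$ form complexes $C^A$ and $C^H$. We obtain an exact sequence $0\to R\otimes C^A\to R\otimes C^H\to C\to0$, and hence an exact sequence
$$0\to R\otimes_{R_A}H_0(C^A)\to R\otimes_{R_H}H_0(C^H)\to P\to0.$$
Both modules $H_0$ are finitely presented, so they have finite resolutions by f.g. projective modules. Induction is exact and $R_A\subset R_H$. Hence $[P]$ comes from $K_0(R_H)$. ∎

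**Remark.** Take $S$ to be a fir and $G=\mathbb Z$. The lemma shows that the stable freeness condition in [HL, Theorem A(a)] always holds. So every skew Laurent polynomial ring over a fir is a pseudo-Sylvester domain.

## 5. Proof of Theorem E

### 5.1. One character per subgroup suffices

The proof of the next lemma is the complexity induction of Hughes [Hu] and Dicks–Herbera–Sánchez [DHS]. We give it in full because our hypothesis is weaker than theirs.

**Lemma 5.1.** *Let $\mathcal D^1,\mathcal D^2$ be epic division $E*G$-rings. Suppose that every f.g. subgroup $H\ne1$ has a nonzero character $\phi\colon H\to\mathbb Z$ for which both rings are $\phi$-free. Then $\mathcal D^1\cong\mathcal D^2$ as $E*G$-rings.*

*Proof.* Map $R=E*G$ diagonally to $\mathcal S=\mathcal D^1\times\mathcal D^2$. Define formal monomials and expressions recursively.

- An *expression* is a finite, possibly empty, sum of monomials.
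- A *monomial* is a product $\gamma b_1^{-1}\cdots b_r^{-1}$ with $r\ge0$. Its *coefficient* $\gamma$ is a homogeneous unit of $R$. Its *denominators* $b_i$ are expressions whose values are invertible in $\mathcal S$.

Coefficients can be moved to the left by conjugating expressions. So the values of expressions form a subring of $\mathcal S$. It suffices to show that every nonzero value is invertible. This subring is then a division ring that projects isomorphically onto both factors.

Define ordinal complexities, using the natural sum $\oplus$, by
$$c'(\gamma b_1^{-1}\cdots b_r^{-1})=\bigoplus_i\omega^{c(b_i)},\qquad c(m_1+\dots+m_s)=\bigoplus_j\omega^{c'(m_j)}.$$
A denominator of $a$ has smaller complexity than $a$. Replacing a summand $\omega^\alpha$ by finitely many smaller powers of $\omega$ lowers a natural sum.

Call an expression *normalized* if one of its monomials has coefficient $1$ and all its denominators are normalized. By induction on depth, every nonempty expression has the same value as some $\gamma a'$, with $a'$ normalized and of the same complexity.

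Suppose that $a$ has least complexity among the expressions whose value is nonzero and not invertible. We may assume that $a$ is normalized. Let $H$ be generated by the degrees of all coefficients occurring in $a$, at any depth. Then $H\ne1$, since otherwise the value of $a$ lies in $E$.

Choose $\phi$ for $H$, with kernel $N$. Every element of $\mathcal D^1_H\times\mathcal D^2_H$ expands as a Laurent series with *components* in $(\mathcal D^1_N\times\mathcal D^2_N)t^i$. Call an expression *mixed* if $\phi$ is nonzero on one of its coefficients, at any depth.

*Claim. Let $b$ be $a$ or an iterated denominator of $a$. If $b$ is mixed, then each of its components is the value of an expression of complexity less than $c(b)$.*

We use induction on depth. If no denominator of $b$ is mixed, its monomials are homogeneous. One has degree zero and another has nonzero degree. So each component is a proper subsum.

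Otherwise, let $d$ be a mixed denominator of $b$. By induction, its components $d_i$ have expressions of complexity less than $c(d)$. Its lowest nonzero component $d_l$ is therefore invertible, by the choice of $a$. By the geometric series, each component of $d^{-1}$ is a finite signed sum of products of $d_l^{-1}$ and the $d_i$. It is thus a sum of monomials whose denominators all have complexity less than $c(d)$.

Consequently, if a monomial $m$ of $b$ has a mixed denominator, each component of $m$ is a finite sum of monomials $m'$ with $c'(m')<c'(m)$. The other monomials of $b$ are homogeneous. This proves the claim.

The expression $a$ is mixed, so its lowest nonzero component is invertible. Hence both coordinates of its value are nonzero, a contradiction. ∎

**Corollary 5.2.** *Let $\mathcal D$ be an epic division $E*G$-ring. Suppose that every f.g. subgroup $H\neq1$ has some nonzero character $\phi$ for which $\mathcal D$ is $\phi$-free. Then $\mathcal D$ is Hughes-free.*

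*Proof.* Let $\psi$ be a nonzero character of a subgroup $G_0$. Let $y$ be a central variable, and define $f\colon R_{G_0}\to\mathcal D((y))$ on homogeneous units by $f(\gamma)=\gamma y^{\psi(\gamma)}$. The division ring $\mathcal D'$ generated by the image is $\psi$-free.

Suppose that $\mathcal D$ is $\phi$-free for a character $\phi$ of $H\le G_0$, with kernel $N$. Since $\mathcal D'_N\subset\mathcal D_N((y))$, comparing coefficients of $y$ shows that $\mathcal D'$ is $\phi$-free too. By Lemma 5.1, $\mathcal D_{G_0}\cong\mathcal D'$. So $\mathcal D$ is $\psi$-free. ∎

### 5.2. Finding one character

Assume the hypotheses of Theorem E, and fix an almost flat embedding $R\subset\mathcal E$. Proposition 3.2 applies to $R_H\subset\mathcal E$ for every $H\le G$. It gives a rank function $\rho_H$ and a division ring of fractions $\mathcal U^H$ of $R_H$.

Induction of modules preserves $\beta$. Hence
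$$\rho_L(A)\le\rho_H(A)\qquad\text{for $H\le L$ and $A$ over $R_H$.}\tag{5.1}$$
The difficulty is that we do not yet know equality, so we cannot regard $\mathcal U^H$ as a subring of $\mathcal U^G$.

**Lemma 5.3.** *Let $N\lhd L\le G$ with $L/N\cong\mathbb Z$, and write $R_L=R_N[t^{\pm1};\sigma]$. Then $\sigma$ extends to $\mathcal U^N$, and $\mathcal U^L$ is the Ore division ring of $\mathcal U^N[t^{\pm1};\sigma]$.*

*Proof.* The automorphism $\sigma$ becomes inner in $\mathcal E$. So it preserves $\beta$ and $\rho_N$, and it extends to $\mathcal U^N$ by (F1). Let $\mathcal U'$ be the Ore division ring in question.

The equality $\dim\mathcal U'\otimes P=\beta(P)$ holds for f.g. projective modules induced from $R_N$. By Lemma 4.2, with $H=A=N$, it holds for all f.g. projective $R_L$-modules. Therefore $\operatorname{rk}_{\mathcal U'}\le\rho_L$.

On matrices over $R_N$ we now have $\rho_N=\operatorname{rk}_{\mathcal U'}\le\rho_L\le\rho_N$. So $\mathcal U^N\subset\mathcal U^L$ by (F1), and $R_L\to\mathcal U^L$ factors through $\mathcal U^N[t^{\pm1};\sigma]$.

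Over this principal ideal domain, a matrix of $\mathcal U'$-rank $r$ factors through a free module of rank $r$. Thus $\rho_L\le\operatorname{rk}_{\mathcal U'}$, and (F1) finishes the proof. ∎

The key step is the following descent, which terminates because supports are finite.

**Lemma 5.4.** *Let $H\le G$ be f.g., and let $A$ be an $m\times n$ matrix over $R_H$. There is a f.g. subgroup $L\ge H$ such that $\rho_L(A)=\rho_G(A)$ and the restriction map $\operatorname{Hom}(L,\mathbb Z)\to\operatorname{Hom}(H,\mathbb Z)$ is injective.*

*Proof.* Put $r=\rho_G(A)$. Call a list of nonzero vectors $y_1,\dots,y_p\in R^n$ a *witness* if the module they generate contains the rows of $A$ and has $\beta\le r$. Witnesses exist: factor $A$ through a projective module $P$ with $\beta(P)=r$, and note that $P\to R^n$ is injective, as in Lemma 3.1.

Each $y_j$ has a finite support in $G$. Choose a witness that minimizes $\sum_j|\operatorname{supp}y_j|$ and, subject to this, maximizes $p$. Multiplying on the left by homogeneous units, arrange that $1\in\operatorname{supp}y_j$ for all $j$.

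Let $L$ be generated by $H$ and these supports, and put $J=\sum_jR_Ly_j$. Since $RJ=R\otimes_{R_L}J$ and $RJ\cap R_L^n=J$, the module $J$ contains the rows of $A$ and $\beta(J)\le r$. By (5.1) and Proposition 3.2(d),
$$r\le\rho_L(A)\le\dim\mathcal U^L\otimes J=\beta(J)\le r.$$
So $\rho_L(A)=r$, and the rows of $A$ span $\mathcal U^L\otimes J$.

Suppose that a nonzero character of $L$ has kernel $N\supset H$. With $t$ as in Lemma 5.3, write $y_j=\sum_it^iy_{ji}$ with $y_{ji}\in R_N^n$. Put $J'=\sum_{j,i}R_Ny_{ji}$. Then
$$J\subset\bigoplus_it^iJ'=R_L\otimes_{R_N}J',$$
so $J'$ contains the rows of $A$. Put $M=J'/R_N^mA$.

The rows of $A$ span $\mathcal U^L\otimes J$, so for each $j$ we have
$$\sum_it^i\otimes\bar y_{ji}=0\quad\text{in}\quad\mathcal U^L\otimes_{\mathcal U^N}(\mathcal U^N\otimes_{R_N}M).$$
The powers of $t$ are independent over $\mathcal U^N$ by Lemma 5.3. So every $\bar y_{ji}$ vanishes in $\mathcal U^N\otimes M$, and $\mathcal U^N\otimes M=0$.

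It follows that $\mathcal U^L\otimes_{R_L}J\to\mathcal U^L\otimes_{R_N}J'$ is onto. Hence $\beta(J')=\dim\mathcal U^N\otimes J'\le r$.

The nonzero $y_{ji}$ therefore form a witness with the same total support size. Some $\operatorname{supp}y_j$ is not contained in $N$, and it contains $1$, so the new list is longer. This contradicts the choice of $p$. ∎

**Proof of Theorem E.** By Proposition 3.2 and (3.2), it suffices to show that $\mathcal U=\mathcal U^G$ is Hughes-free. We verify the hypothesis of Corollary 5.2.

Let $H\ne1$ be f.g. Consider the f.g. subgroups $L\ge H$ for which $\operatorname{Hom}(L,\mathbb Z)\to\operatorname{Hom}(H,\mathbb Z)$ is injective. Choose one with least first Betti number. By local indicability, $L$ has a nonzero character $\phi$, and $\phi|_H\ne0$. We claim that $\mathcal U$ is $\phi|_H$-free.

Put $N=\ker\phi|_H$, let $t$ be as in the definition of freeness, and suppose that $\sum_id_it^i=0$ with $d_i\in\mathcal U_N$. By (F2), using block diagonal matrices, write $d_i=uC^{-1}v_i$ with $u,C,v_i$ over $R_N$. Consider the finitely many matrices
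$$C,\qquad\begin{pmatrix}C&v_i\\u&0\end{pmatrix},\qquad\begin{pmatrix}C&\sum_iv_it^i\\u&0\end{pmatrix}.$$
Over any division ring, their ranks determine whether $C$ is invertible. If it is, they also determine whether $uC^{-1}v_i$ and $\sum_iuC^{-1}v_it^i$ vanish.

Apply Lemma 5.4 to $L$ and the diagonal sum of these matrices, obtaining $L'\ge L$. By (5.1), $\rho_{L'}$ and $\rho_G$ agree on each summand. So $\sum_iuC^{-1}v_it^i=0$ in $\mathcal U^{L'}$.

By the minimality of $L$, the injection $\operatorname{Hom}(L',\mathbb Z)\to\operatorname{Hom}(L,\mathbb Z)$ has finite cokernel. Thus a nonzero multiple of $\phi$ extends to $L'$. Lemma 5.3, applied to the kernel of this extension, shows that each $uC^{-1}v_i$ vanishes in $\mathcal U^{L'}$. Comparing ranks again gives $d_i=0$ in $\mathcal U$. ∎

## 6. Proof of Theorem B

Let $G$ be countable and assume (1)–(3). By (F4) and Lemma 4.1(b), the embedding $K[G]\subset\mathcal D_{K[G]}$ is almost flat. Theorem E gives coherence and the statement on universal localization. If (4) also holds, Theorem D shows that $K[G]$ is a pseudo-Sylvester domain.

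Conversely, let $G$ be finitely presented, and let $K[G]$ be a pseudo-Sylvester domain with universal division ring of fractions $\mathcal U$. Condition (4) holds by (F3).

For (1) we follow [J]. Suppose that $\langle h_1,\dots,h_d\rangle\le G$ has finite abelianization. Some $d$ relations among the $h_i$ have a nonsingular matrix of exponent sums. Their Fox Jacobian becomes invertible under the augmentation $K[G]\to K$, so it is invertible over $\mathcal U$. It annihilates the column $(h_i-1)_i$, so every $h_i=1$.

For (2), the proof of Theorem D shows that Lemma 3.1 applies to $\mathcal U$. The kernel of the map $K[G]^d\to K[G]$ coming from a finite presentation is f.g., hence projective. So $\operatorname{cd}_{\mathbb Q}G=\operatorname{cd}_KG\le2$.

For (3), Theorem E now shows that $H_2(G;\mathcal D_{K[G]})=0$. Since $\mathcal D_{K[G]}$ is a nonzero vector space over $\mathcal D_{\mathbb Q[G]}$, we get $b_2^{(2)}(G)=0$. ∎

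## 7. Proof of Theorem A

Write $G=\langle X\mid w\rangle$, with $w$ cyclically reduced and not a proper power. We use the Freiheitssatz [LS] and the following classical facts, valid when $w$ is nonempty.

- $G$ is locally indicable (Brodskii; see [Ho]).
- The presentation complex is aspherical (Lyndon; see [LS]). So $\operatorname{cd}G\le2$, and for every right module $Q$,
$$H_2(G;Q)=\{q\in Q: q\,(\partial w/\partial x)=0\text{ for all }x\in X\}.$$
- No nonempty proper subword of $w$ is trivial in $G$ [We]. Hence $\partial w/\partial x\neq0$ in $k[G]$ if $x$ occurs in $w$, since its terms are distinct group elements with signs.

It suffices to show that every $R=E*G$ is a pseudo-Sylvester domain, since Theorems D and E then give the remaining assertions. We use induction on $|w|$ and, for fixed length, downward induction on the number of distinct letters in $w$. If at most one letter occurs, then $G$ is free and (F3) applies.

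**Step 1: rewriting.** This is a form of the Magnus–Moldavanskii method. Choose $\phi\colon F(X)\to\mathbb Z$ with $\phi(w)=0$ and with $\phi(a)\ne0$ for some letter $a$ of $w$. In $F(X)*\langle t\rangle$ put
$$x_i=t^i\,x\,t^{-i-\phi(x)}\qquad(x\in X,\ i\in\mathbb Z).$$
Then $x_i=t^ix_0t^{-i}$, and the elements $x_0$ together with $t$ form a basis.

Regard $x_i$ as an edge from $i$ to $i+\phi(x)$ in a graph with vertex set $\mathbb Z$. Reading $w$ from the vertex $0$ gives a closed path. It spells a word $w'$ in the $x_i$ that equals $w$ in $F(X)*\langle t\rangle$. Erasing indices turns $w'$ into $w$. So $w'$ is cyclically reduced, is not a proper power, and has length $|w|$.

Suppose first that each letter of $w$ occurs in $w'$ with only one index, and identify these letters with the corresponding edges. The edge $a$ runs from a vertex $u$ to a different vertex $v$. Put $p_v=a$, and put $p_y=1$ for all other vertices $y$.

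Define an automorphism of $F(X)$ as follows. It sends each letter $x\ne a$ of $w$, running from $y$ to $z$, to $p_yxp_z^{-1}$, and it fixes the remaining letters. Since $p_uap_v^{-1}=1$, it sends the word obtained from $w$ by deleting $a^{\pm1}$ to a conjugate of $w$. So $G$ has a shorter relator, and we are done by induction.

We may therefore assume that $w'$ has more distinct letters than $w$. Let $m_x$ and $M_x$ be the least and greatest indices of $x$ in $w'$, both taken to be $0$ if $x$ does not occur. Put
$$H=\langle x_i\ (x\in X,\ m_x\le i\le M_x)\mid w'\rangle .$$
The inductive hypothesis applies to $H$. By the Freiheitssatz,
$$G':=G*\langle t\rangle=\langle H,t\mid tx_it^{-1}=x_{i+1}\ (m_x\le i<M_x)\rangle$$
is an HNN extension of $H$.

Pull $R$ back along the retraction $G'\to G$ to a crossed product $R'=E*G'$. Then $R=R'_G$ is a retract of $R'$.

**Step 2: an almost flat embedding.** By induction, $R'_H$ and $k[H]$ have Hughes-free division rings. By (F6), $R'$ embeds in a division ring $\mathcal E_0$ that contains $\mathcal D_{R'_H}$.

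Define $\tau\colon G'\to\mathbb Z$ by $\tau(H)=0$ and $\tau(t)=1$. With $z$ a central variable, embed $R'$ in $\mathcal E=\mathcal E_0((z))$ by $\gamma\mapsto\gamma z^{\tau(\gamma)}$ on homogeneous units.

Let $Q$ be $\mathcal E\otimes_EW$ or $M\otimes_E\mathcal E$, for an arbitrary left $R'$-module $W$ or right $R'$-module $M$. Let $Q_0$ be the corresponding module formed with $\mathcal E_0$. Then $Q$ embeds in $Q_0((z))$, and the right action of $G'$ is
$$(qz^j)g=(qg)z^{j\pm\tau(g)},$$
with the sign depending only on which case we are in. By Lemma 4.1(a), nonzero elements of $k[H]$ act injectively on $Q_0$.

Use the one-relator presentation of $G'$ on the generators $x_0$ and $t$. The Fox derivative of its relator with respect to $a_0$ is
$$\sum_ic_it^i,\qquad c_i=\partial w'/\partial a_i\in k[H],$$
and some $c_i$ is nonzero.

Apply this element to a nonzero series with lowest term $qz^j$. The lowest term of the result is $(qc_it^i)z^{j\pm i}\ne0$, where $i$ is the appropriate extreme index with $c_i\ne0$. Hence $H_2(G';Q)=0$.

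By (4.1), the embedding $R'\subset\mathcal E$ is almost flat. So is its restriction to the crossed product of any subgroup, in particular to $R$.

**Step 3: projective modules.** By Step 2 and Proposition 3.2(a), Lemma 4.2 applies to the HNN extension $G'$. By induction $K_0(R'_H)$ is generated by the free module of rank one. So the same is true of $K_0(R')$, and of its retract $K_0(R)$.

Thus all f.g. projective $R$-modules are stably free. By Theorem D, $R$ is a pseudo-Sylvester domain. ∎

## 8. Proof of Theorem C

The module below is modelled on the description of projective ideals of the Weyl algebra by matrices that satisfy the defining relation up to an error of rank one [BW]. We show that it is not free by reducing modulo a valuation that kills the error.

Passing to a double cover of the surface if necessary, we may assume that $\Gamma$ contains $G=F/\langle\!\langle w\rangle\!\rangle$. Here $F$ is free on $X=\{a_1,b_1,\dots,a_g,b_g\}$ with $g\ge2$, and $w=\prod_i[a_i,b_i]$, where $[a,b]=aba^{-1}b^{-1}$. Put $R=K[\Gamma]$.

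**Step 1: construction.** Let $s=2$ if $\operatorname{char}K=0$. Otherwise let $s\in K$ be transcendental over the prime field. Define $\pi\colon F\to GL_2(K)$ by
$$\pi(a_1)=\begin{pmatrix}1+s&0\\0&1\end{pmatrix},\quad\pi(b_1)=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad\pi(a_2)=\begin{pmatrix}1&0\\1&1\end{pmatrix},$$
sending the other generators to $I$. Then $\pi(w)=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$.

Write $[f]$ for the image of $f\in F$ in $G$. Define a ring homomorphism $\Theta\colon\mathbb Z[F]\to M_2(R)$ by $\Theta(f)=\pi(f)[f]$.

Let $B$ be the $2\times4g$ block row with blocks $\Theta(\partial w/\partial x)$, for $x\in X$. Let $C$ be the $4g\times2$ block column with blocks $\Theta(x)-I$, and denote its two columns by $c_1,c_2$. Fox's formula gives $BC=\pi(w)-I$. With $e_1,e_2$ the standard columns, this says
$$Bc_1=0,\qquad Bc_2=se_1 .$$
One entry of $c_1$ is the unit $[a_2]$.

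*The matrix $B$ has a right inverse.* Let $\mathfrak a$ be the right ideal of $\mathbb Z[F]$ generated by the Fox derivatives of $w$. The set $F_0=\{f:f-1\in\mathfrak a\}$ is a subgroup of $F$. Suppose that it contains $a_j,b_j$ for $j<i$, and hence $p=\prod_{j<i}[a_j,b_j]$. With $u=a_ib_ia_i^{-1}$ we have
$$\partial w/\partial a_i=p(1-u),\qquad\partial w/\partial b_i=p(1-ua_i^{-1}u^{-1})a_i .$$
So $F_0$ contains $u$ and $ua_i^{-1}u^{-1}$, and therefore $a_i$ and $b_i$. By induction, $F_0=F$.

Thus the right module spanned by the columns of $B$ contains
$$(\Theta(a_2)-I)e_1=(e_1+e_2)[a_2]-e_1.$$
It also contains $se_1$, so it is all of $R^2$. Choose $B'$ with $BB'=I$.

It follows that
$$P=\{x\in R^{4g}:xc_1=0\}\big/R^2B$$
satisfies $P\oplus R^3\cong R^{4g}$. So $P$ is stably free and nonzero. We show that it has no surjection onto $R$.

**Step 2: normalization.** Suppose that it has one. Since $\{x:xc_1=0\}$ is a summand of $R^{4g}$, there are a row $x$ and a column $y$ with
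$$xc_1=0,\qquad By=0,\qquad xy=1.$$

Replace $K$ by a f.g. subfield containing $s$ and the coefficients of $x$, $y$ and $B'$. The $s$-adic valuation of $\mathbb Q$ or $\mathbb F_p(s)$ extends to a discrete valuation of $K$. Let $\mathcal O$ be its valuation ring, $\varpi$ a uniformizer and $\kappa$ the residue field.

The matrices $B$ and $C$ are defined over $\Lambda=\mathcal O[\Gamma]$. Bars denote reduction to $\bar\Lambda=\kappa[\Gamma]$. This ring is a domain because $\Gamma$ is locally indicable.

Subtract a right multiple of $c_1$ from $y$ to make it zero at the position of the entry $[a_2]$ of $c_1$. The result is nonzero, since its product with $x$ is still $1$. Scale it by a power of $\varpi$ to get a column $y'$ over $\Lambda$ with $\bar y'\ne0$. Then $\bar y'\notin\bar c_1\bar\Lambda$.

Next scale $x$ by a power of $\varpi$ to get a row $x^{(0)}$ over $\Lambda$. As long as the reduction of $x^{(j)}$ lies in $\bar\Lambda^2\bar B$, write $x^{(j)}=f_jB+\varpi x^{(j+1)}$ with $f_j$ and $x^{(j+1)}$ over $\Lambda$. If this never stopped, we would have
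$$x^{(0)}(I-B'B)=\varpi^jx^{(j)}(I-B'B)\quad\text{for all }j.$$
The coefficients of $I-B'B$ have bounded denominators, so the left side would be zero. Then $x\in R^2B$, contradicting $xy=1$. So the process ends at a row $x'$ over $\Lambda$.

Using $Bc_1=0$, we now have, for some integer $l\ge0$,
$$x'c_1=0,\qquad By'=0,\qquad x'y'=\varpi^l,\qquad\bar x'\notin\bar\Lambda^2\bar B,\qquad\bar y'\notin\bar c_1\bar\Lambda .$$

**Step 3: contradiction.** Since $\bar s=0$, the homomorphism $\bar\Theta$ factors through $\mathbb Z[G]$. It makes the rows of length two over $\bar\Lambda$ a right $\kappa[G]$-module, and the columns a left $\kappa[G]$-module. Both modules are free, because $G$ freely permutes the summands $\kappa^2\gamma$, for $\gamma\in\Gamma$.

The complex of rows given by $\bar B$ and $\bar C$ computes the homology of $G$ with coefficients in the first module. The complex of columns computes the cohomology with coefficients in the second. For free coefficients $H_1=0$, and $H^1=0$ by Poincaré duality. So both complexes are exact in the middle.

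It follows that $\bar x'\bar C=(0,\mu)$ with $\mu\ne0$, and that $\bar y'=\bar c_1\nu_1+\bar c_2\nu$ with $\nu\ne0$. Since $\bar\Lambda$ is a domain, $\bar x'\bar y'=\mu\nu\ne0$. Hence $l=0$, so $\mu\nu=1$ and $\mu$ is a unit.

Thus $(0,1)=\mu^{-1}\bar x'\bar C$ vanishes in $H_0(G;\bar\Lambda^2)$. But $(0,1)$ belongs to a basis of the free $\kappa[G]$-module $\bar\Lambda^2$, so its class in $H_0$ is nonzero. This contradiction shows that $P$ is not free. By (F3), $R$ is not a Sylvester domain. ∎

## References

- **[BW]** Yu. Berest, G. Wilson, *Automorphisms and ideals of the Weyl algebra*, Math. Ann. 318 (2000).
- **[Co]** P. M. Cohn, *Free Ideal Rings and Localization in General Rings*, Cambridge University Press, 2006.
- **[DHS]** W. Dicks, D. Herbera, J. Sánchez, *On a theorem of Ian Hughes about division rings of fractions*, Comm. Algebra 32 (2004).
- **[DS]** W. Dicks, E. Sontag, *Sylvester domains*, J. Pure Appl. Algebra 13 (1978).
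- **[FGS]** S. P. Fisher, G. Gardam, P. Sánchez-Peralta, *Stable finiteness and combination theorems for Hughes-free embeddings*, arXiv:2611.34571.
- **[FS]** S. P. Fisher, P. Sánchez-Peralta, *Division rings for group algebras of virtually compact special groups and 3-manifold groups*, arXiv:2303.08165.
- **[Gr]** J. Gräter, *Free division rings of fractions of crossed products of groups with Conradian left-orders*, arXiv:1910.07021.
- **[HL]** F. Henneke, D. López-Álvarez, *Pseudo-Sylvester domains and skew Laurent polynomials over firs*, arXiv:2006.08454.
- **[Ho]** J. Howie, *On locally indicable groups*, Math. Z. 180 (1982).
- **[Hu]** I. Hughes, *Division rings of fractions for group rings*, Comm. Pure Appl. Math. 23 (1970).
- **[J]** A. Jaikin-Zapirain, *The universality of Hughes-free division rings*, Selecta Math. 27 (2021).
- **[JKS]** A. Jaikin-Zapirain, M. Kudlinska, P. Sánchez-Peralta, *Thurston norm, polytopes and splitting complexity*, arXiv:2606.31774.
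- **[JL]** A. Jaikin-Zapirain, M. Linton, *On the coherence of one-relator groups and their group algebras*, arXiv:2303.05976.
- **[JLA]** A. Jaikin-Zapirain, D. López-Álvarez, *The strong Atiyah and Lück approximation conjectures for one-relator groups*, arXiv:1810.12135.
- **[LL]** J. Lewin, T. Lewin, *An embedding of the group algebra of a torsion-free one-relator group in a field*, J. Algebra 52 (1978).
- **[LS]** R. Lyndon, P. Schupp, *Combinatorial Group Theory*, Springer, 1977.
- **[Ma]** P. Malcolmson, *Determining homomorphisms to skew fields*, J. Algebra 64 (1980).
- **[OA]** OpenAI, *Virtual compact specialness of hyperbolic one-relator groups*, preprint, 2026, github.com/openai/math.
- **[Sc]** A. Schofield, *Representations of Rings over Skew Fields*, Cambridge University Press, 1985.
- **[SP]** P. Sánchez-Peralta, *Simon's knot genus problem and Lewin 3-manifold groups*, arXiv:2603.26580.
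- **[Wa]** F. Waldhausen, *Algebraic K-theory of generalized free products*, Ann. of Math. 108 (1978).
- **[We]** C. M. Weinbaum, *On relators and diagrams for groups with one defining relation*, Illinois J. Math. 16 (1972).
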